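# Integrable periodic chains with integrals polynomial in the momenta

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all nearest-neighbour interactions for which a periodic chain of $N\ge4$ equal particles is completely integrable with integrals polynomial in the momenta. The potential is an arbitrary smooth function and the integrals may have any order. We derive a compatibility condition from the determining equations and show that it forces the potential to satisfy a linear ordinary differential equation. Of the resulting potentials, only the harmonic and Toda ones are integrable. In particular, no anharmonic Fermi–Pasta–Ulam–Tsingou chain with four or more particles is integrable in this sense.

## I. Introduction

This article addresses the question of which anharmonic chains are integrable. We consider the classical Hamiltonian

$$H=\frac12\sum_{i=1}^Np_i^2+\sum_{i=1}^NV(r_i),\qquad r_i=q_{i+1}-q_i,\qquad q_{N+1}=q_1+L,\tag{1}$$

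with a fixed length $L$. The real function $V$ is either smooth on $I=\mathbb R$ or real analytic on an open interval $I\ni L/N$. An *integral of order $M$* is a polynomial of degree $M$ in the momenta that Poisson commutes with $H$. Its coefficients are smooth functions on $\Omega=\{q:\ r_i\in I\text{ for all }i\}$. We call the chain *integrable* if it has $N$ functionally independent integrals in involution, of any orders.

Chains with polynomial $V$ were introduced by Fermi, Pasta, Ulam and Tsingou (FPUT) [1]. Two integrable cases are known for every $N$, namely the harmonic chain and the Toda lattice [2–4]:

$$V=Ar^2+Br+C,\qquad V=Ae^{\mu r}+Br+C.\tag{2}$$

It has long been expected that there are no others. The question is delicate, since FPUT chains are close to integrable at low energy [5].

Earlier results restrict either the integrals or the potential. Sawada and Kotera singled out the Toda potential under an ansatz for the integrals [6]. The symmetry approach classifies infinite lattices with local conservation laws [7], but it does not apply to the integrals of a ring of fixed size. Sums of exponentials were treated by Adler and van Moerbeke [8] and by Kozlov and Treshchev [9]. Ziglin's method [10] gives non-integrability for certain homogeneous and polynomial potentials [11, 12].

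Recently, Kaloshin, Koval and Tsodikovich studied the rigidity of the Toda lattice by means of periodic orbits of the three-particle system [13]. They list four or more particles among the open questions. Their approach is dynamical, and the present result does not contain theirs.

Our strategy comes from the work of Popper, Post and Winternitz on superintegrable systems in parabolic coordinates [14]. When a potential is built from functions of one variable, they differentiate a compatibility condition until one such function remains. The resulting linear ODEs fix its general form, and further conditions remove the irrational terms. For a chain the first compatibility condition does not by itself restrict $V$. We apply their idea to the second one, which is linear in each of two neighbouring bonds.

The aim of this article is to prove that **for every $N\ge4$ and every $L$, the chain (1) is integrable if and only if $V$ has one of the forms (2).** The non-integrability criteria that we quote are stated in the Appendix.

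## II. The determining equations

Put $a_i=e_{i+1}-e_i$ and $v_i=a_i\cdot p$, with indices modulo $N$. Any $N-1$ of the $a_i$ are linearly independent. With $\{f,g\}=\partial_qf\cdot\partial_pg-\partial_pf\cdot\partial_qg$, the bracket $\{r_i,v_j\}=g_{ij}=a_i\cdot a_j$ equals $2$ for $j=i$, $-1$ for $j=i\pm1$, and $0$ otherwise.

In this section we allow $H=T+U$ with $T=p^2/2$ and $U=\sum V_i(r_i)$, where the $V_i$ may differ. We write $Df=\{f,T\}=p\cdot\partial_qf$.

Let $X$ be an integral of order $M$, and let $X^{(j)}$ be its component of degree $M-2j$ in $p$. We call $F=X^{(0)}$ the *leading term*. The condition $\{X,H\}=0$ gives

$$DF=0,\qquad DX^{(j+1)}=\{U,X^{(j)}\}\quad(j\ge0).\tag{3}$$

The components of the other parity satisfy a separate system of the same kind.

**Lemma 1.** *Let $Y$ be a homogeneous polynomial of degree $m$ in $p$ with smooth coefficients. Each derivative of order $m+1$ of a coefficient of $Y$ is a universal linear combination of derivatives of the coefficients of $DY$.*

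**Proof.** For a constant vector $\eta$, put $B=\eta\cdot\partial_p$ and $C=[B,D]=\eta\cdot\partial_q$. The operator $C$ commutes with $B$ and $D$. By induction, $D^jB^j\equiv(-1)^jj!\,C^j$ modulo operators ending in $D$ on the right. Take $j=m+1$, use $B^{m+1}Y=0$, and polarize in $\eta$. ∎

Together with (3), the lemma has three consequences.

* **(a)** If $DY=0$, then $Y$ is a polynomial of degree at most $m$ in $q$. In particular, leading terms are polynomials in $(q,p)$.
* **(b)** If $U$ is analytic, so are its integrals, and they continue along every complex path along which $U$ does.
* **(c)** Let $U=\sum_{\gamma\in\Delta}U_\gamma$, where $\Delta\ni0$ is finite and $U_\gamma$ is a polynomial times $e^{\gamma\cdot q}$. Then $X^{(j)}$ has the same form, and its exponents are sums of $j$ elements of $\Delta$.

The next statement is a variant of Ziglin's lemma [10].

**Lemma 2.** *Let $U_n$ be holomorphic on a ball in $\mathbb C^N$ and converge locally uniformly to $U$. Suppose each $T+U_n$ has $N$ algebraically independent commuting integrals of order at most $M$. Then $T+U$ has $N$ commuting integrals whose leading terms are algebraically independent. The same holds if $U_n=U$ is smooth on $\Omega$.*

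**Proof.** The polynomials of degree at most $m$ in the given integrals form a space of dimension $\binom{m+N}N$. It consists of commuting integrals of order at most $Mm$.

By Lemma 1 and Taylor's formula, such an integral is determined by a finite jet at the centre of the ball, and it depends continuously on that jet and on the potential. Choose bases with orthonormal jets and pass to a diagonal subsequence. For every $m$ we obtain a space of integrals of $T+U$ of the same dimension, and all these integrals commute. No limit is needed if $U_n=U$.

Fix a monomial order, and assign to each nonzero integral the largest monomial of its leading term. By (a), the $m$-th space yields $\binom{m+N}N$ distinct monomials of degree at most $2Mm$. A subspace of dimension $N-1$ contains only $O(m^{N-1})$ such exponent vectors. Hence $N$ of the exponent vectors are linearly independent, and the corresponding leading terms are algebraically independent. ∎

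We shall apply Lemma 2 to rescaled potentials $U_n(q)=c_nU(q_n+\varepsilon_nq)$, whose integrals are obtained by rescaling those of $U$.

The leading terms $F_1,\dots,F_N$ given by the lemma commute, so their Hamiltonian vector fields span a Lagrangian subspace at a generic point. This gives:

* **(d)** Two one-forms that annihilate these $N$ vector fields have zero Poisson product. In particular, two functions that commute with $F_1,\dots,F_N$ commute with each other.

We now integrate the first two equations for the $X^{(j)}$. The derivation $\delta f=\{f,F\}$ commutes with $D$. Let $\tilde V_i'=V_i$ and $W=\sum\tilde V_i(r_i)/v_i$, so that $DW=U$. Then

$$X^{(1)}=\delta W+K,\qquad DK=0.\tag{4}$$

Applying (a) to $K\prod v_i^2$ shows that $K$ is a polynomial in $q$.

The absence of poles at $v_i=0$ in (4) is the linear compatibility condition. It holds for any potential if $F$ is divisible by $\prod v_i^3$, so we go on to $DX^{(2)}=\{U,\delta W\}+\{U,K\}$. We have

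$$\{U,K\}=D\{W,K\},\qquad 2\{U,\delta W\}=\delta\{U,W\}-D\{\delta W,W\},$$

$$\{U,W\}=\sum_{i,j}g_{ij}\frac{V_iV_j}{v_iv_j}-DG,\qquad G=\sum_{i,j}g_{ij}\frac{V_i\tilde V_j}{v_iv_j^2}.$$

Therefore $Z=X^{(2)}-\{W,K\}+\frac12\{\delta W,W\}+\frac12\delta G$ satisfies

$$DZ=\delta Q,\qquad Q=\sum_i\frac{V_i^2}{v_i^2}-\sum_iQ_i,\qquad Q_i=\frac{V_iV_{i+1}}{v_iv_{i+1}}.\tag{5}$$

Here $Q$ is the second-order term of classical perturbation theory. The function $Z$ becomes a homogeneous polynomial in $p$ after multiplication by a power of $\prod v_i$.

## III. General form of the potential

From now on $N\ge4$.

**Theorem 1.** *Suppose the chain is integrable and $\Omega$ contains a point with $r_1=r_2=r_3=s$. Then, near $s$, either*

$$V=\sum_{\lambda\in\Lambda}P_\lambda(r)e^{\lambda r}\tag{6}$$

*or*

$$V=P_0(r)+\sum_{z,\kappa}c_{z,\kappa}(r-z)^\kappa,\qquad z\in\mathbb C\setminus\{s\},\quad\kappa\in\{-\tfrac12,-1,-\tfrac32,\dots\}.\tag{7}$$

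*The sums are finite and the $P_\lambda$ are polynomials.*

**Proof.** *Step 1: elimination of the other bonds.* Let $\mathcal E$ be the space of germs at $s$ of smooth complex functions, and let $\mathcal M=\mathcal E/\mathbb C[r]$. The operator $k=d/dr$ is bijective on $\mathcal M$. Put $\mathbb K=\mathbb C(v_1,v_2)$, $t_i=r_i/v_i$ and $\tau=t_1-t_2$. Define

$$\mathcal C=(\mathbb K\otimes\mathcal M\otimes\mathcal M)\big/\operatorname{im}(v_1k_1+v_2k_2),$$

where the subscript of $k$ indicates the factor on which it acts. Since $D\tau=0$, the space $\mathcal C$ is a $\mathbb K[\tau]$-module.

Complete $r_1,r_2$ to coordinates by $N-2$ functions $y$, linear in $q$ and rational in $p$, with $Dy=0$. Let $\mathcal N=\mathbb C(p)[y]\otimes\mathcal E\otimes\mathcal E$ be the space of finite sums of products $b(y,p)f(r_1)g(r_2)$. It maps onto $\mathbb C(p)[y]\otimes_{\mathbb K}\mathcal C$, and $D\mathcal N$ lies in the kernel.

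Each term $V_i^2/v_i^2$ in (5) equals $D$ of $v_i^{-3}\int V_i^2\,dr_i$, so we absorb these terms into $Z$. For $i\ne1$, choose a constant vector $\eta_i$ orthogonal to $a_i$ and $a_{i+1}$, but not to both $a_1$ and $a_2$. This is possible because $N\ge4$.

For large $n$, the operator $\mathcal P=\prod_{i\neq1}(\eta_i\cdot\partial_q)^n$ annihilates every $\delta Q_i$ with $i\neq1$. Hence $D\mathcal PZ=-\mathcal P\delta Q_1$. By Lemma 1, $\mathcal PZ\in\mathcal N$ after $n$ is increased. So $\mathcal P\delta Q_1$ vanishes in $\mathbb C(p)[y]\otimes_{\mathbb K}\mathcal C$.

On that space, $\eta_i\cdot\partial_q$ acts as a nonzero $\mathbb K$-multiple of $k_1$ plus a commuting, locally nilpotent derivative in $y$. It is therefore injective, and $\delta Q_1$ itself vanishes there.

Regard $Q_1$ as a function of $t_1,\tau,v_1,v_2$. The term $\delta t_1\,\partial_{t_1}Q_1$ equals $D(\delta t_1\,Q_1)$, so we obtain

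$$\delta\tau\,[\partial_\tau Q_1]+\delta v_1\,[\partial_{v_1}Q_1]+\delta v_2\,[\partial_{v_2}Q_1]=0.\tag{8}$$

The square brackets denote classes in $\mathcal C$. The coefficients are annihilated by $D$, so they lie in $\mathbb C(p)[y,\tau]$.

*Step 2: the class $[\partial_\tau Q_1]$ is annihilated by a nonzero polynomial in $\tau$.* Suppose not. Then some $\mathbb K[\tau]$-linear map $\mathcal C\to\mathbb K(\tau)$ sends this class to $1$. By (8), there are rational functions $A,B$ of $(\tau,v_1,v_2)$ such that

$$\theta=d\tau+A\,dv_1+B\,dv_2$$

annihilates the vector fields of $F_1,\dots,F_N$. The bonds $2,3$ carry the same germ of $V$. Hence the same is true of $\theta'=d\tau'+A'dv_2+B'dv_3$, where $\tau'=t_2-t_3$, and $A',B'$ are the functions $A,B$ evaluated at $(\tau',v_2,v_3)$.

Using $\{t_i,v_j\}=g_{ij}/v_i$ and $\{t_i,t_j\}=g_{ij}(t_i-t_j)/(v_iv_j)$, property (d) becomes

$$-\frac{\tau}{v_1v_2}-\frac{\tau'}{v_2v_3}+\frac{A+B'}{v_2}-B\Big(\frac2{v_2}+\frac1{v_3}\Big)-A'\Big(\frac1{v_1}+\frac2{v_2}\Big)=0.$$

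The variables $\tau,\tau',v_1,v_2,v_3$ are independent. Differentiating in $\tau$ and comparing powers of $v_3$ gives $\partial_\tau B=0$ and $\partial_\tau A=1/v_1$. Differentiating in $\tau'$ and comparing powers of $v_1$ gives $\partial_{\tau'}A'=0$. These results are contradictory.

Now $\partial_\tau Q_1=-V(r_1)V'(r_2)/v_1$. Clear denominators, give $v_2$ a generic numerical value, and put $\sigma=-v_1/v_2$. We obtain a nonzero polynomial $R$ with coefficients in $\mathbb C(\sigma)$ such that

$$R(r_1+\sigma r_2)\,(V\otimes V')\in(k_2-\sigma k_1)\big(\mathbb C(\sigma)\otimes\mathcal M\otimes\mathcal M\big).\tag{9}$$

*Step 3: a linear equation for $V$.* Assume that $V$ is not of the form (6). Then no nonzero polynomial in $k$ annihilates $V$ in $\mathcal M$, so $V\neq0$ in $\mathcal V=\mathbb C(k)\otimes_{\mathbb C[k]}\mathcal M$. The operator $\nabla=-r$ on $\mathcal V$ satisfies $\nabla(gu)=g'u+g\nabla u$ for $g\in\mathbb C(k)$.

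Let $f(k)$ be a nonzero formal function with $h=f'/f\in\mathbb C((k^{1/d}))$ for some $d$. We call $f$ a *symbol* of $V$ if $\nabla^jV\mapsto f^{(j)}$ extends to a $\mathbb C(k)$-linear map $\varphi:\mathcal V\to f\,\mathbb C((k^{1/d}))$.

Symbols exist. If the $\nabla^jV$ are linearly independent, take $f=1$. Otherwise their minimal linear relation is an ODE in $k$, and every such ODE has a formal solution of the required kind [15, Ch. 3].

Consider the map

$$u\otimes u'\mapsto\big(\varphi(u')/f\big)(\sigma k)\,u.$$

Its values are Laurent series in $\sigma^{1/d}$ with coefficients in $\mathbb C[k^{\pm1/d}]\otimes_{\mathbb C[k^{\pm1}]}\mathcal M$. It annihilates the right side of (9) and sends $V\otimes V'$ to $\sigma V'$. For $u'$ in the span of the $\nabla^jV$ we have $\varphi(\nabla u')=\varphi(u')'$. On such tensors the map therefore turns $r_1+\sigma r_2$ into $r-\sigma h(\sigma k)$. Thus

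$$R\big(r-\sigma h(\sigma k)\big)V'=0.$$

We take the term of lowest order in $\sigma$. If $h=ck^{-e}+\cdots$ with $e>1$ and $c\ne0$, this term says that a nonzero polynomial in $k^{-e}$ annihilates $V'$. Multiplying by its conjugates contradicts our assumption on $V$. Hence $h=m/k+\text{higher terms}$ for some $m\in\mathbb C$, and

$$R_0(r-mk^{-1})\,V'=0\quad\text{in }\mathcal M,\tag{10}$$

where $R_0$ is a nonzero polynomial with constant coefficients.

*Step 4: solution of (10).* The operator $S=r-mk^{-1}$ satisfies $[k,S]=1$. If $(S-z)u=0$, then $(S-z)^jk^ju=(-1)^jj!\,u$. By induction, the generalized eigenspace of $S$ for $z$ is $\mathbb C[k]\ker(S-z)$.

The kernel consists of the $w'$ for which $(r-z)w'-mw$ is a polynomial. It is zero for $z=s$, by smoothness. For $z\neq s$ it is spanned by $w_z'$, where $w_z=(r-z)^m$, multiplied by $\log(r-z)$ if $m\in\mathbb Z_{\ge0}$.

Hence $V=\sum_z\pi_z(k)w_z$ in $\mathcal M$, with polynomials $\pi_z$. In other words, up to a polynomial, $V$ is a combination of powers $(r-z)^\kappa$ with $\kappa\in m-\mathbb Z_{\ge0}$. A logarithmic factor appears when $\kappa\in\mathbb Z_{\ge0}$.

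The $\nabla$-stable lines $\mathbb C(k)w_z$ have symbols $k^{-m-1}e^{-zk}$. They are pairwise non-isomorphic, so their sum is direct. Therefore each nonzero $\pi_z(k)k^{-m-1}e^{-zk}$ is a symbol of $V$.

Its order at $k=0$ is $-\kappa_z-1$, where $\kappa_z=m-\operatorname{ord}_0\pi_z$ is the highest exponent of $V$ at $z$. Repeating the argument with this symbol gives $\kappa_z\in-\kappa_z-1-\mathbb Z_{\ge0}$. Thus $\kappa_z\in\{-\frac12,-1,\dots\}$, which proves (7). ∎

**Corollary 1.** *The potential of an integrable chain is analytic on $I$, and it has the form (6) or (7) there.*

**Proof.** If $I=\mathbb R$, Theorem 1 applies at every $s$, so $V$ is analytic. In either case, apply it at $s=L/N$ and continue analytically. ∎

## IV. The absence of singular terms

**Theorem 2.** *If a chain with potential (7) is integrable, then all $c_{z,\kappa}$ vanish.*

**Proof.** Suppose not. Let $\kappa$ be the least exponent that occurs, and let it occur at $z$. By (b), the integrals continue to complex configurations. In the limiting systems below, $r_i=a_i\cdot q$.

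*Case $\kappa\ne-2$.* Move $r_1$ and $r_2$ close to $z$, on the same branch of $V$. At least two bonds remain, so they can be kept at regular points. Magnifying and applying Lemma 2, we find that

$$U=(r_1^\kappa+r_2^\kappa)/\kappa$$

has $N$ independent commuting integrals. By (b), they are holomorphic over the universal cover of $\{r_1r_2\neq0\}$.

This system has the solution $q=\phi(t)(a_1+a_2)$ with $\dot\phi^2=\frac2\kappa(1-\phi^\kappa)$. The variational equation in the direction $a_1-a_2$ splits off and reads $\ddot\xi=-3(\kappa-1)\phi^{\kappa-2}\xi$. In Yoshida's variable $x=\phi^\kappa$ [11] it becomes

$$2\kappa x(1-x)\xi''+\big(2(\kappa-1)-(3\kappa-2)x\big)\xi'+3(\kappa-1)\xi=0.\tag{11}$$

Write $\kappa=-n/2$. The exponent differences of this hypergeometric equation are

$$\frac2n,\qquad\frac12,\qquad\frac{\sqrt{25n^2+56n+16}}{2n}.$$

The radicand equals $97$ for $n=1$, and it lies strictly between $(5n+5)^2$ and $(5n+6)^2$ for $n\ge2$. So the third difference is irrational. The first is not in $\frac12+\mathbb Z$, because $n\ne4$. By (A2), the Zariski closure of the monodromy group $\mathcal G$ of (11) has a non-solvable identity component.

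On the universal cover, the phase curve is the Riemann surface of the pair $\log x$, $\sqrt{1-x}$. This is an Abelian covering of the $x$-line. The monodromy along the phase curve therefore contains the commutator subgroup of $\mathcal G$. By (A1), the closure of that subgroup has an Abelian identity component. Then the closure of $\mathcal G$ has a solvable one, a contradiction.

*Case $\kappa=-2$.* Now move $r_1,r_2,r_3$ close to $z$. If $N\ge5$, the other bonds can be kept at regular points. If $N=4$, then $r_4$ is near $L-3z$, where the exponents of $V$ are at least $-2$. Lemma 2 gives $N$ commuting integrals, with independent leading terms, for

$$U=\sum_ic_ir_i^{-2},\qquad c_1=c_2=c_3=1.$$

All other $c_i$ vanish, except possibly $c_4$ when $N=4$.

Take any local integral of order $M$ of this system, with leading term $F$, and keep only its components $X^{(j)}$. With $\tilde V_i=-c_i/r_i$, both $X^{(1)}$ and $Z-X^{(2)}$ are rational.

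Continue the integral around $r_i=0$ along a line $q+tp$. By (5), $X^{(2)}$ changes by $2\pi\sqrt{-1}\,\delta S_i$, where

$$S_i=\operatorname{Res}_{r_i=0}Q\,dt=-2c_i\sum_{j=i\pm1}c_jJ_{ij}^{-3},\qquad J_{ij}=r_iv_j-r_jv_i.$$

The change in the integral is again an integral. Hence $\{S_i,F\}$ is either zero or the leading term of an integral of order $M-4$. Iterating, we see that $F$ is a polynomial in time along the flow of $S_i$.

Suppose $S_i$ is a nonzero multiple of a sum of one or two terms $J_{ij}^{-3}$. Consider the flow of that sum on the real open set where these $J_{ij}$ are positive. The sum is conserved, so the $J_{ij}$ stay away from zero. Each $J_{ij}$ generates rotations, so $|q|$ and $|p|$ are conserved. The flow is thus complete and bounded, and therefore $\{S_i,F\}=0$.

If $c_4=0$, this applies to $S_1$ and $S_3$. So every leading term commutes with $J_{12}$ and $J_{23}$. These generate rotations in two distinct planes with a common line. They do not commute, contrary to (d).

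If $N=4$ and $c_4\ne0$, it applies to $S_2$ and $S_4$. Let $J$ be the angular momentum vector in the three-dimensional span of the $a_i$, so that $J_{ij}=J\cdot(a_i\times a_j)$. Where $J$ is a nonzero multiple of $a_1$, we have $J_{21}=J_{41}=0$, while $J_{23}$, $J_{43}$ and $\{J_{21},J_{41}\}$ are nonzero. Hence $J_{21}^4J_{41}^4\{S_2,S_4\}$ is nonzero there, again contrary to (d). ∎

## V. Exponential and polynomial potentials

### A. Exponential potentials

**Theorem 3.** *If a chain with potential (6) is integrable and $V$ is not a polynomial, then $V=Ae^{\mu r}+Br+C$.*

Take $\Lambda$ to consist of the exponents that actually occur, and let $\mu\in\Lambda$ have the largest modulus. Put $P=P_\mu$ and $\alpha=\mu a_1$. Following the idea of Refs. [8, 9], we first isolate the system

$$H_\alpha=T+P(r_1)e^{\mu r_1}.$$

Write $r=r_1$, $v=v_1$ and $u=e^{\mu r}$. Decompose $q=\frac r2a_1+y$ and $p=\frac v2a_1+p_\perp$, with $y$ and $p_\perp$ orthogonal to $a_1$. The motion is

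$$\dot r=v,\qquad\dot v=-2(P'+\mu P)u,\qquad\dot y=p_\perp.$$

It conserves $p_\perp$ and $E=v^2/4+Pu$. On a level set of these, any polynomial in $r,y,u,v$ is uniquely a sum $\sum Y_m(r,y)b_m$, where $b_{2j}=u^j$ and $b_{2j+1}=u^jv$.

**Lemma 3.** *Let $\beta=\lambda a_2$. Suppose that, on a level set, $Y=\sum Y_mb_m\neq0$ satisfies*

$$\frac d{dt}\big(Ye^{\beta\cdot q}\big)=G(r,y)\,e^{\beta\cdot q}$$

*with $G$ a polynomial. Then $\lambda/\mu\in\mathbb Z_{\ge0}$. If $\lambda=0$, then $Y$ depends only on $y$. If $\lambda=\mu$, then $P$ is constant.*

**Proof.** We have $\beta\cdot q=-\lambda r/2+\beta\cdot y$. Let $m$ be the highest index with $Y_m\ne0$. The coefficient of $b_{m+1}$ on the left must vanish, which gives

$$\partial_rY_m+\tfrac12(m\mu-\lambda)Y_m=0\qquad(m\text{ even}),$$

$$P\big(\partial_rY_m+\tfrac12(m\mu-\lambda)Y_m\big)+\tfrac12P'Y_m=0\qquad(m\text{ odd}).$$

The highest power of $r$ gives $\lambda=m\mu$. For $m=0$ we get $\partial_rY_0=0$. For $m=1$ we get $\partial_r(PY_1^2)=0$, so $P$ is constant. ∎

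**Proof of Theorem 3.** Apply (c) with $\Delta=\{\lambda a_i:\lambda\in\Lambda,\ 1\le i\le N\}\cup\{0\}$. Let $[\,\cdot\,]_\gamma$ denote the part with exponent $\gamma$.

*The leading terms.* The vector $\alpha$ has maximal length in $\Delta$, so $j\alpha$ is a sum of $j$ elements of $\Delta$ in only one way. By (3),

$$X^\alpha=\sum_j[X^{(j)}]_{j\alpha}$$

is an integral of $H_\alpha$. Lemma 3 with $\lambda=0$ shows that $X^\alpha$ depends only on $y$ on each level set. This is a polynomial identity in $r,y,u,v$ modulo $v^2=4(E-Pu)$, so we may set $u=0$ in it. We find that $F$ is even in $v$ and invariant under translation along $a_1$.

The same argument applies to every $a_i$. Together with $DF=0$, this shows that $F$ depends only on $p$. Consequently $F=\Phi(v^2/4,p_\perp)$ and $X^\alpha=\Phi(E,p_\perp)$ for a polynomial $\Phi$.

*A second exponent.* Let $\beta=\lambda a_2$, in one of two situations:

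1. $\lambda\in\Lambda\setminus\{0,\mu\}$;
2. $\Lambda\subset\{0,\mu\}$ and $\lambda\in\{0,\mu\}$.

We claim that if $\gamma_0+\dots+\gamma_j=\beta+j\alpha$ with $\gamma_l\in\Delta$, then one $\gamma_l$ is $\beta$ and the others are $\alpha$.

Choose $\zeta$ with $a_1\cdot\zeta=1/\mu$, $a_2\cdot\zeta=0$, and $a_i\cdot\zeta=-1/((N-2)\mu)$ for $i\ge3$. The numbers $1-\operatorname{Re}(\gamma_l\cdot\zeta)$ are nonnegative and add up to $1$. If $\gamma_l$ is not a multiple of $a_1$, its number is at least $\frac12$. Equality requires $N=4$ and $\gamma_l\in\{-\mu a_3,-\mu a_4\}$.

If two such $\gamma_l$ occur, then $-\mu\in\Lambda$ and all the others equal $\alpha$. Since any three $a_i$ are independent, $\beta+\alpha=-\mu(a_3+a_4)$, so $\lambda=\mu$. This happens in neither situation.

So at most one $\gamma_l$ is not a multiple of $a_1$. If $\lambda\ne0$, it must be $\beta$, and the rest equal $\alpha$ by maximality. If $\lambda=0$, there is no such $\gamma_l$, and each $\gamma_l$ is $0$ or $\alpha$. The claim follows.

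By the claim and (3), the function $X^\beta=\sum_j[X^{(j+1)}]_{\beta+j\alpha}$ satisfies $\{X^\beta,H_\alpha\}=\{U_\beta,X^\alpha\}$. Along the motion of $H_\alpha$, this reads

$$\frac d{dt}\big(X^\beta-\Phi_EU_\beta\big)=\big(\partial_{p_\perp}\Phi-\Phi_E\,p_\perp\big)\cdot\partial_yU_\beta.$$

The $N$ polynomials $\Phi$ given by Lemma 2 have independent gradients at a generic value of $(E,p_\perp)$. Fix such a level set and take linear combinations. For every $\eta\perp a_1$, we obtain $\eta\cdot\partial_qU_\beta=\frac d{dt}(Ye^{\beta\cdot q})$ with $Y$ a polynomial in $r,y,u,v$. Choose $\eta$ with $a_2\cdot\eta=1$ and $a_1\cdot\eta=a_N\cdot\eta=0$.

*Conclusion.* For $\lambda\neq0$, the function $\eta\cdot\partial_qU_\beta=(P_\lambda'+\lambda P_\lambda)(r_2)e^{\lambda r_2}$ is nonzero. Lemma 3 and $|\lambda|\le|\mu|$ then force $\lambda=\mu$. So situation 1 does not occur, and $\Lambda\subset\{0,\mu\}$.

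Taking $\lambda=\mu$ shows that $P$ is constant. Taking $\lambda=0$ shows that $\eta\cdot\partial_qU_0$ is independent of $r$, where $U_0=\sum P_0(r_i)$. Thus

$$0=(a_1\cdot\partial_q)(\eta\cdot\partial_q)U_0=-P_0''(r_2).$$

Hence $P_0$ is linear. ∎

### B. Polynomial potentials

**Theorem 4.** *A chain whose potential is a polynomial of degree $n\ge3$ is not integrable.*

**Proof.** Suppose it is. By Lemma 2 and (c), the homogeneous potential $U=\frac1n\sum r_i^n$, with $r_i=a_i\cdot q$, has $N$ independent commuting polynomial integrals. We exhibit a real point $c\ne0$ with $\nabla U(c)=c$ at which the Hessian

$$(n-1)\sum_ir_i^{n-2}a_ia_i^T$$

has an eigenvalue forbidden by (A3).

*Odd $n$.* Take a maximum of $U$ on the unit sphere and rescale it. Since $\sum r_i=0$ and $r\neq0$, the two smallest entries $r_i,r_j$ have a negative sum. There is a vector that changes $r_i$ by $1$, changes $r_j$ by $-1$, and leaves the other bonds fixed. The Hessian is negative on it, so it has a negative eigenvalue.

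*Even $n$.* Any nonzero real solution of

$$r_i=2r_i^{n-1}-r_{i-1}^{n-1}-r_{i+1}^{n-1}\tag{12}$$

gives the point $c=\sum r_i^{n-1}a_i$. Put $w_i=r_i^{n-2}$ and $\mathsf B_{ij}=\sqrt{w_iw_j}\,g_{ij}$. The nonzero eigenvalues of the Hessian are those of $(n-1)\mathsf B$. It suffices to find an eigenvalue of $\mathsf B$ in $(\frac13,1)$, since the Hessian then has one in $(1,n-1)$.

If $N$ is even, take $r_i=(-1)^i\rho$ with $\rho^{n-2}=\frac14$. Then $\cos^2(\pi/N)\in[\frac12,1)$ is an eigenvalue of $\mathsf B$.

If $N$ is odd, then $N\ge5$. Maximize $\sum_{i=0}^{N-1}(f_i+f_{i+1})^2$ subject to

$$f_0=f_N=0,\qquad f_i=f_{N-i}\ge0,\qquad\sum f_i^{n/(n-1)}=1.$$

The maximizer is positive for $0<i<N$. Otherwise, raising a zero entry next to a positive one, together with its mirror image, would gain at first order and cost only at higher order. After rescaling, $\rho_i=f_i^{1/(n-1)}$ satisfies $\rho_i=2f_i+f_{i-1}+f_{i+1}$ for $0<i<N$. Hence $r_i=(-1)^i\rho_i$, with $r_N=0$, solves (12).

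Delete the zero row and column of $\mathsf B$, and conjugate by the signs $(-1)^i$. The result is tridiagonal with positive entries, and it has the positive eigenvector $(\sqrt{w_i}\rho_i)$ with eigenvalue $1$. By the Perron–Frobenius theorem, its eigenvalues on vectors antisymmetric under $i\mapsto N-i$ are less than $1$. We show that one of them exceeds $\frac13$.

Let $\rho_i$ be maximal, with $i\le(N-1)/2$. Then $w_i\ge\frac14$. If $i<(N-1)/2$, the vector $e_i-e_{N-i}$ has Rayleigh quotient $2w_i\ge\frac12$.

If $i=(N-1)/2$, put $x=\rho_{i-1}/\rho_i\in(0,1]$. Then $w_i=1/(3+x^{n-1})$ and $w_{i-1}=x^{n-2}w_i$. On antisymmetric vectors supported at $i-1$, $i$ and their mirror images, the quadratic form has the matrix

$$\mathsf A=\begin{pmatrix}w_i&\sqrt{w_iw_{i-1}}\\ \sqrt{w_iw_{i-1}}&2w_{i-1}\end{pmatrix}.$$

Since $w_i-\frac13=-xw_{i-1}/3$, we have

$$\det\big(\mathsf A-\tfrac13\big)=w_{i-1}\Big(\tfrac x3\big(\tfrac13-2w_{i-1}\big)-w_i\Big)\le w_{i-1}\big(\tfrac19-\tfrac14\big)<0.$$

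So $\mathsf A$ has an eigenvalue greater than $\frac13$, as required. ∎

## VI. Final list of integrable potentials

**Theorem 5.** *Let $N\ge4$. The chain (1) is integrable if and only if $V$ has one of the forms (2), with real constants.*

**Proof.** Suppose the chain is integrable. By Corollary 1 and Theorem 2, $V$ has the form (6). Theorems 3 and 4 leave only (2). The constants may be taken real because $V$ is real.

Conversely, the terms $Br+C$ add only the constant $BL+NC$ to $H$, and $L$ is removed by a translation of $q$. For the harmonic chain, the energies of the $N$ normal modes are independent and commute. For the Toda lattice, the integrals of Hénon and Flaschka [3, 4] have these properties. ∎

**Corollary 2.** *For every $N\ge4$ and every admissible $L$, none of the following chains is integrable:*

* *the FPUT chain $V=\frac12r^2+\frac\alpha3r^3+\frac\beta4r^4$ with $(\alpha,\beta)\neq(0,0)$;*
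* *the Lennard-Jones chain $V=r^{-12}-2r^{-6}$;*
* *the Morse chain $V=(1-e^{-r})^2$;*
* *the rotor chain $V=-\cos r$.*

## VII. Conclusions

Allowing integrals of arbitrary order produces no new integrable periodic chains with four or more particles. The reason is that each pair of neighbouring bonds can be isolated in condition (5), which then yields a linear equation for the potential. The situation resembles separation in parabolic coordinates [14], where linear equations exclude exotic potentials.

The bound $N\ge4$ is sharp. For $N=3$ all pairs of particles are neighbours and the three vectors $a_i$ lie in one plane, so the elimination in Section III fails. Further integrable cases then exist. Examples are the elliptic Calogero–Moser system [16] and the potential $V=r^4$ with $L=0$, which is rotationally invariant because $\sum r_i^4=\frac12(\sum r_i^2)^2$. We have not classified the case $N=3$.

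Our theorem concerns complete integrability with integrals polynomial in the momenta. It does not exclude an incomplete set of additional integrals, or integrals with transcendental dependence on the momenta. Those questions, and the quantum analogue, are not treated here.

## Appendix: Criteria for non-integrability

**(A1)** (Morales-Ruiz and Ramis [17]) Suppose a holomorphic Hamiltonian system with $N$ degrees of freedom has $N$ independent commuting meromorphic integrals near a non-stationary phase curve. Then the differential Galois group of the variational equation along that curve has an Abelian identity component. This group contains the monodromy group.

**(A2)** (Kimura [18]) Consider a hypergeometric equation with exponent differences $\theta_1,\theta_2,\theta_3$. Suppose the Zariski closure of its monodromy group has a solvable identity component. Then one of the following holds:

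* some $\theta_1\pm\theta_2\pm\theta_3$ is an odd integer;
* two of the $\theta_i$ lie in $\frac12+\mathbb Z$;
* all three $\theta_i$ are rational.

**(A3)** (Morales-Ruiz and Ramis [19]) Let $U$ be a real homogeneous polynomial of degree $n\ge3$, and let $\nabla U(c)=c$ at a real point $c\neq0$. Suppose $T+U$ has $N$ independent commuting meromorphic integrals. Then each eigenvalue of the Hessian at $c$ is, for some $j\in\mathbb Z$, one of

$$j+\frac n2j(j-1),\qquad\frac{n-1}{2n}+\frac n2j(j+1),\qquad\frac{(b+2nj)^2-(n-2)^2}{8n}.$$

The last family occurs only for the following values:

| $n$ | $b$ |
|---|---|
| $3$ | $2,\ \frac32,\ \frac65,\ \frac{12}5$ |
| $4$ | $\frac83$ |
| $5$ | $\frac{10}3,\ 4$ |

By inspection, none of these eigenvalues is negative, and for even $n$ none lies in $(1,n-1)$.
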